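\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Ran}{Ran}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution for the sine-Hilbert equation]{Soliton resolution and growth of Sobolev norms for the sine-Hilbert equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the sine-Hilbert equation $H\partial_t\theta=\sin\theta$ on the line: every solution with $e^{i\theta}\in 1+H^{1/2}(\R)$ splits, in the energy norm, into explicit traveling kinks and breathers, with no radiation. No smallness, weighted decay, or spectral hypothesis is needed. Multiple eigenvalues of the Lax operator cause concentration at fixed points of space. As a result, every solution of topological degree at least two has $\dot H^s$ norm at least $|t|^{2s-1-o(1)}$ for all $s>\frac12$, and this exponent is optimal. For data that merely have finite energy, we determine how the energy is distributed among speeds and show that resolution can fail.
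\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:1}

Our subject is the long-time behavior of the sine-Hilbert equation,
\begin{equation}\label{sH}\tag{sH}
\partial_t\theta=-H\sin\theta,\qquad \theta:\R_t\times\R_x\to\R,
\end{equation}
where $H$ is the Hilbert transform \eqref{H}. Written as $H\partial_t\theta=\sin\theta$, it is the light-cone sine-Gordon equation with $\partial_x$ replaced by $H$. The same replacement of one derivative leads from KdV to Benjamin--Ono. The equation goes back to Degasperis, Santini, and Ablowitz \cite{DS83,DSA85}, who found it to be completely integrable. We describe solutions through the circle-valued field $m=e^{i\theta}$. The conserved energy is
\[
\mathcal E=\int(1-\cos\theta)\,dx=\tfrac12\|m-1\|_{L^2}^2.
\]

The best known solutions are the $N$-kinks of Matsuno \cite{Mat86,Mat87}. They can be written as
\begin{equation}\label{kinks}
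m(t,x)=\frac{\Phi(x)-t-i}{\Phi(x)-t+i},\qquad \Phi(x)=\frac{x-x_0}{v}+\sum_{k=1}^{N-1}\frac{\mu_k}{y_k-x},
\end{equation}
with $v,\mu_k>0$ and distinct $y_k\in\R$. For $N=1$ this is a wave of speed $v$ whose profile is the Peierls--Nabarro dislocation; see \cite{Tol97}. For $N\geq2$, one kink travels away while the others collapse onto the points $y_k$. Matsuno also showed that these solutions are linearly stable \cite{Mat01}.

For general decaying data, Santini, Ablowitz, and Fokas \cite{SAF87} set up an inverse scattering scheme based on a matrix Riemann--Hilbert problem and found the spectrum to be purely discrete. This suggests that all solutions resolve into solitons. However, there may be infinitely many eigenvalues, they may be multiple, and the linearized equation has no dispersion at all. To our knowledge, neither soliton resolution nor the nonlinear asymptotic stability of a single kink has been proved.

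We settle both questions. The coherent structures that appear are the following.

\begin{defi}[Traveling multibreathers]\label{D:B}
Fix a speed $v>0$ and a finite nonempty set of frequencies $\Omega=-\Omega\subset(-1,1)$. For $\om\in\Omega$, fix centers $x_\om=x_{-\om}\in\R$ and numbers $\kappa_\om=\overline{\kappa_{-\om}}$ with $|\kappa_\om|^2=1-\om^2$, and put $\kappa_\om(t)=e^{-it\om}\kappa_\om$. The associated \emph{multibreather} is
\begin{equation}\label{B}
B(t,x)=\frac{\det[x-M(t)-i\Gamma(t)]}{\det[x-M(t)+i\Gamma(t)]},
\end{equation}
where the matrices $M$ and $\Gamma$ are indexed by $\mu,\om\in\Omega$ and
\begin{equation}\label{M}
M_{\mu\om}(t)=\begin{cases}x_\om+vt-\dfrac{iv\om}{1-\om^2},&\mu=\om,\\[2mm]
iv\,\dfrac{\kappa_\mu(t)/\kappa_\om(t)-1}{\mu-\om},&\mu\ne\om,\end{cases}
\qquad \Gamma_{\mu\om}(t)=\frac{v}{\kappa_\om(t)}.
\end{equation}
\end{defi}

These functions are unimodular and rational in $x$, and quasiperiodic in the frame moving with speed $v$. The choice $\Omega=\{0\}$ gives the kink ($\kappa_0=1$) and the antikink ($\kappa_0=-1$). The choice $\Omega=\{\pm\om\}$ gives the breather
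\[
\tan\frac\theta2=-\frac{2v}{k}\cdot\frac{y\cos\tau+v\om^{-1}k^{-2}\sin\tau}{y^2+v^2(\om^2k^{-4}-\om^{-2}\sin^2\tau)},
\]
where $y=x-x_\om-vt$ and $\kappa_\om(t)=ke^{-i\tau}$ with $k>0$.

The parameters will be read off from a bounded selfadjoint Lax operator on $L^2(\R)$:
\begin{equation}\label{L}
L=i(qHq+pHp),\qquad p=\sin\tfrac\theta2,\quad q=\cos\tfrac\theta2 .
\end{equation}
Let $\Sigma$ be the set of its eigenvalues in $(-1,1)$. For $\om\in\Sigma$, let $E_\om$ be the eigenprojection and $d_\om$ its rank, and set
\begin{equation}\label{v}
v_\om=\tfrac1\pi\|E_\om p\|_{L^2}^2,\qquad \mathcal S=\{v_\om:\om\in\Sigma\},\qquad \Omega_v=\{\om\in\Sigma: v_\om=v\}.
\end{equation}
We will see that $\Sigma$, $d_\om$, and $v_\om$ are conserved.

\begin{theorem}[Soliton resolution]\label{T:res}
Let $m(t)$ be a finite-energy solution to \eqref{sH} for which $[H,m(0)]$ is compact on $L^2(\R)$. This holds if $m(0)-1\in H^{1/2}(\R)$, or if $m(0)-1$ is continuous and vanishes at infinity. Then $\mathcal S\subset(0,\infty)$ and $\mathcal E=2\pi\sum_{v\in\mathcal S}v|\Omega_v|$. For each $v\in\mathcal S$ there is a multibreather $B_v$, with speed $v$ and frequencies $\Omega_v$, which solves \eqref{sH}. For every $\eps>0$, the remainder
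\[
r_\eps(t)=m(t)-1-\sum_{v\in\mathcal S,\ v>\eps}\bigl(B_v(t)-1\bigr)
\]
satisfies
\begin{equation}\label{res}
\lim_{|t|\to\infty}\|r_\eps(t)\|_{L^2}^2=4\pi\sum_{v\in\mathcal S,\ v\le\eps}v|\Omega_v|,
\end{equation}
which tends to zero as $\eps\to0$.
\end{theorem}

The same multibreathers appear in both time directions, so collisions shift neither centers nor phases. The remaining parameters of $B_v$ are given in Proposition~\ref{P:eig}. Theorem~\ref{T:res} has the following consequence for perturbations of \eqref{kinks}.

\begin{corollary}[Asymptotic stability]\label{C:stab}
Let $m_*$ be the initial value of an $N$-kink \eqref{kinks} with speed $v_*$, and let $\eps>0$. If $\|m(0)-m_*\|_{H^{1/2}}$ is sufficiently small, then there is a kink $B$ of speed $v$, with $|v-v_*|<\eps$, so that for every $R>0$,
\[
\lim_{|t|\to\infty}\|m(t)-B(t)\|_{L^2(|x-vt|\le R)}=0\quad\text{and}\quad \lim_{|t|\to\infty}\|m(t)-B(t)\|_{L^2(\R)}<\eps.
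\]
\end{corollary}

Collapsing structures are invisible in the energy norm. They are detected by the conserved, scale-invariant quantity
\begin{equation}\label{rho}
\tfrac1{2\pi}\|m\|_{\dot H^{1/2}}^2=\int\rho(x)\,dx,\qquad \rho(x)=\frac1{4\pi^2}\int\frac{|m(x)-m(y)|^2}{|x-y|^2}\,dy.
\end{equation}

\begin{theorem}[Concentration and growth]\label{T:growth}
Suppose $m(0)-1\in H^{1/2}(\R)$.\\
{\upshape (i)} The resolution holds in $H^{1/2}$ exactly when all $\om\in\Sigma$ are simple. In general,
\[
\lim_{\eps\to0}\lim_{|t|\to\infty}\|r_\eps(t)\|_{\dot H^{1/2}}^2=2\pi\sum_{\om\in\Sigma}(d_\om-1)(1-\om^2).
\]
{\upshape (ii)} For each $\om\in\Sigma$ there are $d_\om-1$ distinct points $y_{\om,k}\in\R$ so that
\[
\lim_{|t|\to\infty}\int F(x)\rho(t,x)\,dx=\sum_{\om\in\Sigma}(1-\om^2)\sum_{k=1}^{d_\om-1}F(y_{\om,k})\quad\text{for all }F\in C_0(\R).
\]
{\upshape (iii)} If some $d_\om\geq2$, then
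\begin{equation}\label{growth}
\liminf_{|t|\to\infty}\frac{\log\|m(t)\|_{\dot H^s}}{\log|t|}\geq 2s-1\quad\text{for every }s>\tfrac12.
\end{equation}
This happens whenever $|\deg m(0)|\geq2$. The exponent $2s-1$ is optimal.
\end{theorem}

Here $\deg m$ is minus the Fredholm index of the Toeplitz operator with symbol $m$. It equals the winding number when $m-1\in H^s$ with $s>\frac12$. Thus entire connected components of the $H^s$ phase space consist of orbits that grow at least polynomially. Unbounded Sobolev orbits of Hamiltonian equations have been much sought after since Bourgain's question \cite{Bou00}. The closest comparison is the cubic Szeg\H{o} equation on the line, which is formally the small-amplitude resonant limit of \eqref{sH}. There, Pocovnicu \cite{Poc11} obtained growth from a double singular value of a Hankel operator with rational symbol, and G\'erard--Pushnitski \cite{GP22} found a dense $G_\delta$ set of unbounded orbits.

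Our last theorem shows that the compactness assumption in Theorem~\ref{T:res} cannot be dropped, and describes what survives without it.

\begin{theorem}[General finite-energy data]\label{T:energy}
For every finite-energy solution and every bounded continuous $F$,
\begin{equation}\label{macro}
\lim_{|t|\to\infty}\int F\bigl(\tfrac xt\bigr)\bigl(1-\cos\theta(t,x)\bigr)\,dx=2\pi\sum_{\om\in\Sigma}v_\om F(v_\om)+2F(0)\|p_c\|_{L^2}^2,
\end{equation}
where $p_c$ is the component of $p(0)$ in the continuous subspace of $L(0)$. However, there is a nontrivial solution for which this limit is $\mathcal E F(1)$, and yet
\begin{equation}\label{spread}
\lim_{|t|\to\infty}\ \sup_{a\in\R}\ \|m(t)-1\|_{L^2(|x-a|\le1)}=0.
\end{equation}
\end{theorem}

The proofs rest on an explicit formula. Such formulas were found for Benjamin--Ono by G\'erard \cite{Ger23}, and for the Szeg\H{o} equation on the line in \cite{GP24,Poc11}. They have recently led to soliton resolution theorems for Benjamin--Ono \cite{GGM26}, for the Szeg\H{o} equation \cite{GG26}, and for half-wave maps \cite{TT26,HWM26}. The formulas in \cite{Ger23,GP24} involve a dissipative position operator on the Hardy space. Ours lives on all of $L^2(\R)$ and involves a selfadjoint trace-class perturbation of multiplication by $x$.

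The paper is arranged as follows. Section~\ref{S:2} collects elementary facts and a weighted estimate. Section~\ref{S:3} verifies the Lax equation and computes how multiplication by $x$ acts on eigenfunctions. The explicit formula is derived in Section~\ref{S:4}. In Section~\ref{S:5} we identify an asymptotic velocity operator, prove Theorem~\ref{T:energy}, and find the profile seen in each moving window. Section~\ref{S:6} assembles the profiles and proves the resolution statements. Section~\ref{S:7} estimates the rate of concentration and proves \eqref{growth}.

\section{Notation and preliminaries}\label{S:2}

Inner products are antilinear in the first argument, $\|\cdot\|$ is the $L^2(\R)$ norm or the operator norm, and $(f\otimes g)h=\langle g,h\rangle f$. Functions are identified with multiplication operators. We set
\begin{equation}\label{H}
Hf(x)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{f(y)}{x-y}\,dy,\qquad S=iH.
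\end{equation}
Then $S=\pm1$ on the Hardy spaces $L^2_\pm$ of functions with frequencies $\pm\xi\geq0$. Cotlar's identity reads
\begin{equation}\label{Cotlar}
H(rHf)=(Hr)(Hf)-H(f\,Hr)-rf\quad\text{for } r,f\in L^2\cap L^\infty.
\end{equation}
Sobolev norms are defined with the unitary Fourier transform, and $\|m\|_{\dot H^s}$ means $\|m-1\|_{\dot H^s}\in[0,\infty]$. We write $W=\{f:\langle x\rangle f\in L^2\}$ and $W^*=\langle x\rangle L^2$.

If $\theta_0$ is measurable with finite energy, then $\varphi\mapsto-H\sin(\theta_0+\varphi)$ is a globally Lipschitz map of $L^2(\R;\R)$ to itself. Hence \eqref{sH} has a unique global solution with $\theta-\theta_0\in C^1(\R;L^2)$. This is what we mean by a finite-energy solution. Equivalently, $m\in C(\R;1+L^2)$ is unimodular and satisfies
\begin{equation}\label{meq}
m(t)=m(0)-i\int_0^t m\,H(\Im m)\,ds.
\end{equation}
Gronwall's inequality, applied to $\theta(t,\cdot+h)-\theta(t)$, shows that $\dot H^s$ regularity of $\theta$ persists for $0<s\le1$.

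\begin{lemma}\label{L:inner}
Let $\Phi$ be meromorphic on $\C$ and real on $\R$. Suppose that it maps the upper half-plane to itself and that $\Phi(iy)/(iy)\to1/v>0$ as $y\to\infty$. Then $m=\frac{\Phi-t-i}{\Phi-t+i}$ is a solution of energy $2\pi v$, and $m(t)-1\in L^2_+$.
\end{lemma}

\begin{proof}
The function $m(t)$ is inner, so $\Re(1-m)$ is the Poisson integral of $1-\cos\theta\geq0$. By monotone convergence, $\mathcal E=\lim_{y\to\infty}\pi y\Re(1-m(t,iy))=2\pi v$. Thus $m-1\in L^2_+$, and so $H\Im m=1-\Re m$. Direct differentiation gives $\partial_tm=-im(1-\Re m)$, which yields \eqref{meq}.
\end{proof}

The next lemma is needed only in Section~\ref{S:7}.

\begin{lemma}\label{L:weights}
Fix $0<\gamma<\frac12$ and let $w(x)=\min\{1,\max\{\delta,|x-a|\}\}^{-\gamma}$. Uniformly for $a\in\R$ and $0<\delta<1$,
\[
\|wHw^{-1}\|\lesssim_\gamma1\quad\text{and}\quad\iint\frac{|m(x)-m(y)|^2}{|x-y|^2}\frac{w(x)^2}{w(y)^2}\,dx\,dy\lesssim_\gamma\|m\|_{\dot H^{1/2}}^2.
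\]
\end{lemma}

\begin{proof}
We may take $a=0$. With $r=\max\{|x/y|,|y/x|\}$, we have $r^{-\gamma}\le w(x)/w(y)\le r^\gamma$. The kernel of $wHw^{-1}-H$ is therefore bounded by $(r^\gamma-1)/|x-y|$. Schur's test with the function $|x|^{-1/2}$ gives the first claim.

Let $I_j=\{2^j\le|x|<2^{j+1}\}$, and let $e_{j,k}^2$ be the mean of $|m(x)-m(y)|^2$ over $I_j\times I_k$. By \eqref{rho}, $\sum_je_{j,j+1}^2\lesssim\|m\|_{\dot H^{1/2}}^2$. The triangle inequality gives $e_{j,j+n}\le\sum_{l=j}^{j+n-1}e_{l,l+1}$. On the blocks with $|j-k|\le1$ we have $r\le4$. The other blocks contribute at most a constant times
\[
\sum_{n\geq2}2^{-(1-2\gamma)n}\sum_je_{j,j+n}^2\le\sum_{n\geq2}n^22^{-(1-2\gamma)n}\sum_je_{j,j+1}^2.\qedhere
\]
\end{proof}

\section{The Lax pair and its spectral theory}\label{S:3}

The kernel of $L$ is of integrable type in the sense of \cite{IIKS90}, so $L$ is naturally tied to a matrix Riemann--Hilbert problem, as is the scattering theory of \cite{DSA85,SAF87}. We will not use that theory.

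Finite energy means $p\in L^2$; note that $q\in W^*\setminus L^2$. Besides $L$, we use
\[
A=pHp,\qquad K=pHq-qHp,\qquad \nu=q+ip=e^{i\theta/2}.
\]
The operator $A$ is skew-adjoint, and $K$ is selfadjoint with real kernel
\begin{equation}\label{Kker}
K(x,y)=\frac{p(x)q(y)-q(x)p(y)}{\pi(x-y)},\qquad |K(x,y)|=\frac{|m(x)-m(y)|}{2\pi|x-y|}.
\end{equation}
Expanding, we find $L-K=\nu S\bar\nu$ and $L+K=\bar\nu S\nu$. Both are involutions, so
\begin{equation}\label{LK}
L^2+K^2=1,\qquad LK+KL=0.
\end{equation}
After conjugation by $\nu$, everything depends only on $m$:
\begin{equation}\label{tilde}
\tilde L:=\nu L\bar\nu=\tfrac12(S+mS\bar m),\quad \tilde K:=\nu K\bar\nu=\tfrac12[S,m]\bar m,\quad 2i\nu p=m-1.
\end{equation}
Thus $K$ is compact exactly when $[H,m]$ is. By \eqref{rho} and \eqref{Kker},
\begin{equation}\label{trace}
\|m\|_{\dot H^{1/2}}^2=2\pi\tr K^2=2\pi\tr(1-L^2).
\end{equation}
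This gives compactness when $m-1\in H^{1/2}$. When $m-1\in C_0(\R)$, compactness of $[H,m]$ follows by uniform approximation of $m-1$ with test functions.

\subsection{The Lax equation}

In terms of $p$ and $q$, equation \eqref{sH} reads
\begin{equation}\label{pq}
\partial_tq=pH(pq),\qquad\partial_tp=-qH(pq)=(A+iL)p.
\end{equation}
The operators $A(t)$ and $L(t)$ are contractions and are strongly continuous in $t$. The Dyson series therefore gives unitary operators $U(t)$ with $\partial_tU=AU$ strongly and $U(0)=1$.

\begin{prop}\label{P:Lax}
For every finite-energy solution,
\begin{equation}\label{conj}
L(t)=U(t)L(0)U(t)^*\quad\text{and}\quad p(t)=U(t)e^{itL(0)}p(0).
\end{equation}
In particular, $\mathcal E$, $\|m\|_{\dot H^{1/2}}$, $\Sigma$, $d_\om$, $v_\om$, and the compactness of $K$ are conserved.
\end{prop}

\begin{proof}
Let $r=pq$ and $b=Hr$. Tested between functions in $L^2\cap L^\infty$, the operator $L(t)$ is $C^1$ in time, and \eqref{pq} gives
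\[
-i\partial_tL=p[b,H]q-q[b,H]p.
\]
On the other hand, $-i[A,L]=pHrHq-qHrHp$, and \eqref{Cotlar} says that $HrH=[b,H]-r$. The two expressions agree. By density, $L(t)-L(0)=\int_0^t[A,L]\,ds$ strongly, which gives the first identity in \eqref{conj}. The second follows from the first and \eqref{pq}. The conservation laws now follow using \eqref{LK} and \eqref{trace}.
\end{proof}

\subsection{Eigenfunctions}

We first observe that
\begin{equation}\label{pm1}
p\perp\ker(L-1)\quad\text{and}\quad p\perp\ker(L+1).
\end{equation}
Indeed, $L$ is the average of the unitary operators $\nu S\bar\nu$ and $\bar\nu S\nu$. So $Lh=\pm h$ forces $\nu h,\bar\nu h\in L^2_\pm$. Then $ph\in L^2_\pm\cap L^1$, and such functions have integral zero.

To commute $L$ with $x$, we use the cutoff $\chi=(1+i\eps x)^{-1}\in L^2_-$, where $\eps>0$. Since $x\chi(x)-y\chi(y)=(x-y)\chi(x)\chi(y)$, we have
\begin{equation}\label{com}
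[x\chi,L]=\tfrac i\pi\bigl(\chi q\otimes\bar\chi q+\chi p\otimes\bar\chi p\bigr).
\end{equation}
Using $q^2=1-p^2$, $S\chi=-\chi$, and $S\bar\chi=\bar\chi$, we also find
\begin{equation}\label{Lq}
(L+1)(\chi q)=iK(\chi p),\qquad(L-1)(\bar\chi q)=iK(\bar\chi p).
\end{equation}
Both right-hand sides converge in $L^2$ to $iKp$ as $\eps\to0$.

If $K$ is compact, then \eqref{LK} shows that $L$ has pure point spectrum and that each $\om\in\Sigma$ is isolated, with $d_\om<\infty$. The next proposition plays the role of Wu's identity for Benjamin--Ono \cite{Wu16}. It also parallels the description of Schmidt subspaces of Hankel operators in \cite{GP22,Poc11}.

\begin{prop}\label{P:eig}
Suppose $K$ is compact and let $\om\in\Sigma$.\\
{\upshape (i)} We have $a_\om:=\|E_\om p\|>0$ and $E_\om Kp=\kappa_\om E_\om p$, where $|\kappa_\om|^2=1-\om^2$.\\
{\upshape (ii)} The eigenfunction $\phi_\om=E_\om p/a_\om$ satisfies
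\begin{equation}\label{xphi}
x\phi_\om=c_\om q+\xi_\om,\qquad c_\om=-\frac{a_\om}{\pi\kappa_\om},\qquad (L-\om)\xi_\om=\frac{ia_\om}\pi\bigl(\kappa_\om^{-1}Kp-p\bigr),
\end{equation}
with $\xi_\om\in L^2$. Setting $x_\om=\Re\langle\phi_\om,\xi_\om\rangle$, we have for $\mu\in\Sigma\setminus\{\om\}$,
\begin{equation}\label{entries}
\langle\phi_\om,\xi_\om\rangle=x_\om-\frac{iv_\om\om}{1-\om^2},\qquad\langle\phi_\mu,\xi_\om\rangle=\frac{ia_\mu a_\om}{\pi}\,\frac{\kappa_\mu/\kappa_\om-1}{\mu-\om}.
\end{equation}
Moreover, $-\om\in\Sigma$, $v_{-\om}=v_\om$, $x_{-\om}=x_\om$, and $\kappa_{-\om}=\overline{\kappa_\om}$.\\
{\upshape (iii)} The orthogonal complement of $\phi_\om$ in $\Ran E_\om$ has an orthonormal basis $\eta_1,\dots,\eta_{d_\om-1}$ with
\begin{equation}\label{eta}
(x-y_k)\eta_k=b_k\phi_\om,\qquad\langle\eta_k,\xi_\om\rangle=\overline{b_k},
\end{equation}
where the $y_k=y_{\om,k}$ are distinct real numbers and $b_k\neq0$.
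\end{prop}

\begin{proof}
Let $\phi\in\Ran E_\om$. By \eqref{Lq}, $(1-\om)\langle\bar\chi q,\phi\rangle=i\langle K\bar\chi p,\phi\rangle$. Hence, as $\eps\to0$,
\[
c_\eps:=\frac{i\langle\bar\chi q,\phi\rangle}{\pi(1+\om)}\longrightarrow c(\phi):=-\frac{\langle Kp,\phi\rangle}{\pi(1-\om^2)}.
\]
Put $\xi^\eps=x\chi\phi-c_\eps\chi q$. When we apply $L-\om$ and use \eqref{com} and \eqref{Lq}, the multiples of $\chi q$ cancel:
\[
(L-\om)\xi^\eps=-\tfrac i\pi\langle\bar\chi p,\phi\rangle\chi p-ic_\eps K\chi p.
\]
The right side converges in $L^2$. Since $\om$ is isolated, so does $(1-E_\om)\xi^\eps$. As $\xi^\eps$ converges in $W^*$, so does $E_\om\xi^\eps$; lying in a fixed finite-dimensional space, it converges in $L^2$ as well. Thus $\xi^\eps\to\xi:=x\phi-c(\phi)q$ in $L^2$, and
\begin{equation}\label{star}
(L-\om)\xi=-\tfrac i\pi\langle p,\phi\rangle p-ic(\phi)Kp.
\end{equation}

Applying $E_\om$ to \eqref{star}, for every $\phi$, we obtain
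\[
(1-\om^2)\,E_\om p\otimes E_\om p=E_\om Kp\otimes E_\om Kp.
\]
So $\phi\perp p$ implies $\phi\perp Kp$, and then \eqref{star} gives $x\phi\in\Ran E_\om$. Multiplication by $x$ has no eigenvectors, so this cannot hold for all $\phi\in\Ran E_\om$. Therefore $E_\om p\ne0$, and (i) follows.

Taking $\phi=\phi_\om$ gives \eqref{xphi}, and pairing with $\phi_\mu$ gives the second formula in \eqref{entries}. For the first, note that $|x\phi_\om|^2-|c_\om|^2\in L^1+L^2$. Hence
\[
\Im\langle\phi_\om,x\chi\phi_\om\rangle=-\int\frac{\eps\,|x\phi_\om|^2}{1+\eps^2x^2}\,dx\longrightarrow-\pi|c_\om|^2=-\frac{v_\om}{1-\om^2}.
\]
By \eqref{Lq}, $c_\eps\langle\phi_\om,\chi q\rangle\to-iv_\om/(1+\om)$. Subtracting gives $\Im\langle\phi_\om,\xi_\om\rangle$. The symmetries hold because complex conjugation anticommutes with $L$ and fixes $p$, $q$, and $Kp$.

For (iii), we have seen that $x$ maps the orthogonal complement of $\phi_\om$ in $\Ran E_\om$ into $\Ran E_\om$. Its compression to this complement is symmetric, and diagonalizing it gives the first identity in \eqref{eta}. Here $b_k\ne0$, as $x$ has no eigenvectors. The $y_k$ are distinct, since $\eta_k$ is a multiple of $\phi_\om/(x-y_k)$. Finally, \eqref{Lq} gives $(1+\om)\langle\eta_k,\chi q\rangle\to i\langle\eta_k,Kp\rangle=0$, so $\langle\eta_k,\xi_\om\rangle=\langle x\eta_k,\phi_\om\rangle=\overline{b_k}$.
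\end{proof}

\section{The explicit formula}\label{S:4}

From now on, $L$, $p$, $q$, and the spectral data refer to time zero unless a time is displayed. Define the trace-class selfadjoint operator
\[
J(t)=\frac1\pi\int_0^te^{isL}p\otimes e^{isL}p\,ds.
\]
A time integral of the same form appears in the Szeg\H{o} formula of \cite{GP24}.

\begin{prop}\label{P:EF}
For every finite-energy solution, $U(t)$ is an isomorphism of both $W$ and $W^*$, and
\begin{equation}\label{Heis}
q(t)=U(t)q,\qquad xU(t)=U(t)\bigl(x+J(t)\bigr),
\end{equation}
the latter as maps $W\to L^2$ and $L^2\to W^*$. Consequently, for $z\in\C\setminus\R$,
\begin{equation}\label{EF}
\int\frac{m(t,x)-1}{x-z}\,dx=2i\,\bigl\langle q-ie^{itL}p,\ (x+J(t)-z)^{-1}e^{itL}p\bigr\rangle.
\end{equation}
\end{prop}

\begin{proof}
For $g\in W$ we have $xHg=H(xg)+\frac1\pi\int g$. Therefore
\[
[x,A(t)]=\tfrac1\pi\,p(t)\otimes p(t)\quad\text{on }W.
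\]
So $A(t)$ is uniformly bounded and strongly continuous on $W$ and, by duality and density, on $W^*$. The series for $U(t)$ and its inverse thus converge on these spaces too. On $W^*$ we have $A(t)q(t)=p(t)H(p(t)q(t))$, so \eqref{pq} gives $q(t)=U(t)q$. On $W$, \eqref{conj} gives
\[
\partial_t(U^*xU)=U^*[x,A]U=\partial_tJ.
\]
This proves \eqref{Heis} on $W$, and on $L^2$ by continuity. Since $m(t)-1=2i(q(t)+ip(t))p(t)$, formula \eqref{EF} follows from \eqref{conj} and \eqref{Heis}.
\end{proof}

\begin{corollary}\label{C:evol}
Suppose $K$ is compact and $\om\in\Sigma$. Then
\[
\phi_\om(t)=e^{it\om}U(t)\phi_\om,\qquad\kappa_\om(t)=e^{-it\om}\kappa_\om,\qquad x_\om(t)=x_\om+v_\om t.
\]
The functions $\eta_k(t)=e^{it\om}U(t)\eta_k$ satisfy \eqref{eta} at time $t$, with unchanged $y_k$ and $b_k$. Moreover,
\begin{equation}\label{moving}
(x-v_\om t)\phi_\om(t)=c_\om(t)q(t)+U(t)h_\om(t),
\end{equation}
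where $\{h_\om(t):t\in\R\}$ is precompact in $L^2$. In particular,
\begin{equation}\label{tight}
\sup_t\|\phi_\om(t)\|_{L^2(|x-v_\om t|>R)}\lesssim_\om R^{-1/2}\quad\text{for }R\geq1.
\end{equation}
\end{corollary}

\begin{proof}
The formula for $\phi_\om(t)$ follows from \eqref{conj}. By \eqref{xphi} and \eqref{Heis},
\[
x\phi_\om(t)=e^{it\om}c_\om q(t)+e^{it\om}U(t)\bigl(\xi_\om+J(t)\phi_\om\bigr).
\]
Since $q(t)\notin L^2$, this is the decomposition \eqref{xphi} at time $t$, and we can read off $\kappa_\om(t)$. Next,
\[
J(t)\phi_\om=\frac{a_\om}\pi\int_0^te^{is(L-\om)}p\,ds=v_\om t\,\phi_\om+\bigl(e^{it(L-\om)}-1\bigr)g,
\]
where $g=\frac{a_\om}{i\pi}(L-\om)^{-1}(1-E_\om)p$ is orthogonal to $\Ran E_\om$. This gives $x_\om(t)$ and \eqref{moving}. Precompactness holds because $L$ has pure point spectrum. Dividing \eqref{moving} by $x-v_\om t$ gives \eqref{tight}.

Lastly, $J(t)\eta_k=0$, since $\eta_k\perp e^{isL}p$ for all $s$. So \eqref{Heis} gives the first identity in \eqref{eta} at time $t$, and the second follows from it as before.
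\end{proof}

\section{Asymptotic profiles}\label{S:5}

Apply the mean ergodic theorem to conjugation by $e^{isL}$ on the Hilbert--Schmidt class. Together with \eqref{pm1}, it shows that
\begin{equation}\label{V}
\tfrac1tJ(t)\longrightarrow V:=\tfrac1\pi\sum_{\om\in\Sigma}E_\om p\otimes E_\om p\quad\text{in norm as }|t|\to\infty.
\end{equation}
The operator $V$ commutes with $L$. It is the asymptotic velocity, and a window of speed $v$ sees only $\ker(V-v)$. For Benjamin--Ono, where the velocity is a multiple of the Lax operator, the corresponding splitting into a kernel and its orthogonal complement is used in \cite{BKV26,GGM26}.

\begin{lemma}\label{L:vel}
Consider any finite-energy solution. If $F$ is bounded and continuous, then $U(t)^*F(x/t)U(t)\to F(V)$ strongly as $|t|\to\infty$. Consequently, for $v\in\R$ and $R>0$,
\begin{equation}\label{window0}
\lim_{|t|\to\infty}\|U(t)h\|_{L^2(|x-vt|\le R)}=0,
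\end{equation}
uniformly for $h$ in precompact subsets of $\ker(V-v)^\perp$.
\end{lemma}

\begin{proof}
By \eqref{Heis}, the operator in question is $F(\frac1t(x+J(t)))$. By \eqref{V}, $\frac1t(x+J(t))\to V$ pointwise on the common core $W$. This implies strong resolvent convergence, and hence the first claim; see \cite[Theorems VIII.20 and VIII.25]{RS}. If $F=1$ near $v$, then the upper limit in \eqref{window0} is at most $\|F(V)h\|$. This tends to zero as $F$ decreases to $1_{\{v\}}$. Uniformity follows since $U(t)$ is unitary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:energy}]
The integral in \eqref{macro} equals $2\langle p(t),F(x/t)p(t)\rangle$, and the right side equals $2\langle p,F(V)p\rangle$. By \eqref{conj}, it suffices to prove
\begin{equation}\label{goal}
\bigl[F\bigl(\tfrac1t(x+J(t))\bigr)-F(V)\bigr]e^{itL}h\longrightarrow0
\end{equation}
for a total set of $h\in L^2$. Lemma~\ref{L:vel} covers eigenvectors of $L$.

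Now let $h$ lie in the continuous subspace, with spectral support compactly contained in $(-1,1)$. Put $h_s=e^{isL}h$ and take $\eps=1/|t|$ in $\chi$. Since $|1-\chi|^2=\Re(i\eps x\chi)$, integrating \eqref{com} gives
\[
\|(1-\chi)h_t\|^2\le\|(1-\chi)h\|^2+\frac1{\pi t}\int_0^t\sum_{f\in\{p,q\}}\bigl|\langle h_s,\chi f\rangle\langle\bar\chi f,h_s\rangle\bigr|\,ds.
\]
By \eqref{Lq}, the modulus of each inner product here equals $|\langle e^{isL}h',g\rangle|+o(1)$, uniformly in $s$, with $g\in\{p,Kp\}$ and $h'\in\{h,(L\pm1)^{-1}h\}$. By Wiener's theorem, the time average tends to zero. Hence $(1-\chi)h_t\to0$, and so $\frac xt\chi h_t\to0$. As $Vh_t=0$, \eqref{V} gives $\frac1t(x+J(t))\chi h_t\to0$. Together with $\chi h_t-h_t\to0$, this proves \eqref{goal}.

For the example, apply Lemma~\ref{L:inner} with $v=1$ and
\[
\Phi(z)=z+\sum_{k\in\mathbb Z\setminus\{0\}}|k|^{1/2}\Bigl(\frac1{k-z}-\frac1k\Bigr).
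\]
Here $2i\nu p=m-1\in L^2_+$ and $2i\bar\nu p=1-\bar m\in L^2_-$, so $Lp=0$. Thus $v_0=1$, and the limit \eqref{macro} is $\mathcal EF(1)$. On the other hand, $\Im\Phi(a+i)\to\infty$ as $|a|\to\infty$, and so
\[
\sup_{a\in\R}|1-m(t,a+i)|=\sup_{a\in\R}\frac2{|\Phi(a+i)-t+i|}\longrightarrow0\quad\text{as }|t|\to\infty.
\]
Since $\Re(1-m)$ is the Poisson integral of $\frac12|m-1|^2$, this yields \eqref{spread}.
\end{proof}

For the rest of the paper, $K$ is compact. By \eqref{pm1} and Proposition~\ref{P:eig}, we have $v_\om>0$ for all $\om\in\Sigma$, and
\begin{equation}\label{sum}
p(t)=\sum_{v\in\mathcal S}p_v(t),\qquad p_v(t):=\sqrt{\pi v}\sum_{\om\in\Omega_v}\phi_\om(t),\qquad\|p_v(t)\|^2=\pi v|\Omega_v|,
\end{equation}
where the first sum is orthogonal. In particular, $\mathcal E=2\pi\sum v|\Omega_v|$. Hence each $\Omega_v$ is finite, and only finitely many speeds exceed any given $\eps>0$. Let $B_v$ be the multibreather with speed $v$, frequencies $\Omega_v$, and the parameters $x_\om,\kappa_\om$ of Proposition~\ref{P:eig}.

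\begin{prop}\label{P:profile}
For each $v\in\mathcal S$ and $R>0$, as $|t|\to\infty$,
\begin{equation}\label{profile}
\|m(t)-B_v(t)\|_{L^2(|x-vt|\le R)}\to0\quad\text{and}\quad\|2i\nu(t)p_v(t)-(B_v(t)-1)\|\to0.
\end{equation}
\end{prop}

\begin{proof}
Let $o(1)$ denote any term that tends to zero in $L^2(|x-vt|\le R)$. Form the row vectors $\vec\phi=(\phi_\om(t))$ and $\vec c=(c_\om(t))$, indexed by $\Omega_v$, and the column vector $\vec a$ with all entries $\sqrt{\pi v}$. Then $p_v(t)=\vec\phi\,\vec a$ and $\vec a\,\vec c=-\Gamma(t)$.

The space $\ker(V-v)$ is spanned by $\{\phi_\om:\om\in\Omega_v\}$. Split $h_\om(t)$ in \eqref{moving} into its component in this space and the rest. The coefficients of the first part are given by \eqref{entries} at time $t$, while \eqref{window0} applies to the second. Treat $e^{itL}p$ in \eqref{conj} in the same way. Using Corollary~\ref{C:evol}, we obtain
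\begin{equation}\label{system}
\vec\phi\,\bigl(x-M(t)\bigr)=q(t)\,\vec c+o(1),\qquad p(t)=\vec\phi\,\vec a+o(1),
\end{equation}
with $M(t)$ as in \eqref{M}.

Define the polynomials $Q=\det(x-M(t))$ and $P=\vec c\,\adj(x-M(t))\,\vec a$. They are real, because complex conjugation acts on $M$ and $\vec c$ by the permutation $\om\mapsto-\om$. In the variable $x-vt$, their coefficients are bounded uniformly in time; $Q$ is monic of degree $n=|\Omega_v|$, and $\deg P<n$. The rank-one determinant formula gives $Q\pm iP=\det(x-M\mp i\Gamma)$, so
\begin{equation}\label{BPQ}
B_v=\frac{Q+iP}{Q-iP}.
\end{equation}

Multiplying the first relation in \eqref{system} on the right by $\adj(x-M(t))\vec a$ gives $Qp(t)-Pq(t)=o(1)$. Since $m(t)=(q(t)+ip(t))^2$, we have
\[
|m(t)-B_v(t)|=\frac{2|Qp(t)-Pq(t)|}{\sqrt{P^2+Q^2}}.
\]
For any $\delta>0$, this is $o(1)$ on the set where $|Q|\geq\delta$. The complementary set has measure at most $2n\delta^{1/n}$, and there $|m-B_v|\le2$. Letting $\delta\to0$ proves the first claim.

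By \eqref{tilde} and \eqref{system}, the second claim then holds on each window. For large $R$, both of its terms have norm $O(R^{-1/2})$ outside the window, uniformly in $t$. This follows from \eqref{tight} and $|B_v-1|\le2|P/Q|$.
\end{proof}

\section{Soliton resolution and asymptotic stability}\label{S:6}

\begin{proof}[Proof of Theorem~\ref{T:res}]
By \eqref{tilde}, \eqref{sum}, and \eqref{profile},
\[
\Bigl\|r_\eps(t)-2i\nu(t)\sum_{v\le\eps}p_v(t)\Bigr\|\longrightarrow0,
\]
which gives \eqref{res}.

It remains to show that $B_v$ is a solution. By \eqref{BPQ} and dominated convergence, $B_v(t,\cdot+vt)-1\in L^2$ depends continuously on the numbers $\kappa_\om(t)$. Choose $t_k\to\infty$ with $e^{it_k\om}\to1$ for all $\om\in\Omega_v$. By \eqref{profile}, the solutions $m_k(t,x)=m(t+t_k,x+vt_k)$ converge to $B_v(t,x)$ in $L^2_{\mathrm{loc}}$ for every $t$. They are unimodular and have equal energies. Hence $m_kH\Im m_k$ is bounded in $L^2$ and converges weakly to $B_vH\Im B_v$ for every $t$. We may therefore pass to the limit in \eqref{meq}.
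\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:stab}]
The function $m_*$ is a finite Blaschke product. By \eqref{tilde}, $\tilde K_*$ is the orthogonal projection onto $L^2_+\ominus m_*L^2_+$, a space which contains $m_*-1$. By \eqref{LK}, this space is $\ker\tilde L_*$, and the rest of the spectrum of $\tilde L_*$ lies in $\{\pm1\}$.

As $m(0)\to m_*$ in $H^{1/2}$, dominated convergence shows that $\tilde K\to\tilde K_*$ in Hilbert--Schmidt norm. Thus $\tilde L=S-\tilde K$ converges in norm, and its spectral projection for $(-\frac12,\frac12)$ converges in norm to $\tilde K_*$. So $\tilde K$ is eventually positive definite on the range of this projection. But \eqref{LK} gives $\langle\phi,K\phi\rangle=0$ whenever $L\phi=\om\phi$ with $\om\ne0$. Hence zero is the only eigenvalue in $(-\frac12,\frac12)$. As $K$ commutes with $E_0$, we have $K\phi_0=\kappa_0\phi_0$, and so $\kappa_0=1$.

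It follows that $v_0\to v_*$ and $\sum_{\om\ne0}v_\om\to0$. Eventually, then, $\Omega_{v_0}=\{0\}$ and $B_{v_0}$ is a kink. Now apply \eqref{profile}, and \eqref{res} with threshold $v_0/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:growth}{\upshape(i)} and {\upshape(ii)}]
Fix $v\in\mathcal S$ and a sequence $|t_k|\to\infty$. After passing to a subsequence, the $\kappa_\om(t_k)$ converge, and so $B_v(t_k,\cdot+vt_k)$ converges in $1+L^2$ to some $B_\infty$ of the form \eqref{BPQ}. We claim that
\begin{equation}\label{Bnorm}
\|B_\infty\|_{\dot H^{1/2}}^2=2\pi\sum_{\om\in\Omega_v}(1-\om^2).
\end{equation}
Translate by $vt_k$. By \eqref{tilde} and \eqref{profile}, $\tilde L(t_k)$ converges strongly to the operator $\tilde L_\infty$ of $B_\infty$, and $2i\nu(t_k)p_v(t_k)\to B_\infty-1$ in $L^2$. Comparing moments, we see that the spectral measure of $B_\infty-1$ for $\tilde L_\infty$ is $4\pi v\sum_{\om\in\Omega_v}\delta_\om$. So every $\om\in\Omega_v$ is an eigenvalue of $\tilde L_\infty$.

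For $B_\infty$ we may take $(q,p)=(Q,P)/\sqrt{P^2+Q^2}$. The polynomial
\[
\frac{P(x)Q(y)-Q(x)P(y)}{x-y}
\]
has degree less than $|\Omega_v|$ in each variable. By \eqref{Kker}, $K_\infty$ therefore has rank at most $|\Omega_v|$. Now \eqref{Bnorm} follows from \eqref{LK} and \eqref{trace}.

By quasiperiodicity, every $B_v(t,\cdot+vt)$ is itself such a limit, and so also has the norm \eqref{Bnorm}. Hence the convergence to $B_\infty$ is strong in $H^{1/2}$. Meanwhile, $m(t_k,\cdot+vt_k)-B_\infty\rightharpoonup0$ in $H^{1/2}$. Profiles with different speeds are asymptotically orthogonal. Expanding the square and using \eqref{trace}, we find
\[
\lim_{|t|\to\infty}\|r_\eps(t)\|_{\dot H^{1/2}}^2=2\pi\sum_{\om\in\Sigma}d_\om(1-\om^2)-2\pi\sum_{v_\om>\eps}(1-\om^2).
\]
This proves (i).

For (ii), \eqref{Kker} gives $\int F\rho(t)\,dx=\tr(FK(t)^2)$ for bounded $F$. Thus
\begin{equation}\label{rhosum}
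\rho(t)=\sum_{\om\in\Sigma}(1-\om^2)\Bigl(|\phi_\om(t)|^2+\sum_k|\eta_{\om,k}(t)|^2\Bigr).
\end{equation}
Since $v_\om>0$, \eqref{tight} shows that $\phi_\om(t)\to0$ in $L^2_{\mathrm{loc}}$. By \eqref{eta}, the unit vector $\eta_{\om,k}(t)$ then tends to zero in $L^2$ outside any neighborhood of $y_{\om,k}$. As $\sum d_\om(1-\om^2)<\infty$, we may take the limit in \eqref{rhosum} term by term.
\end{proof}

\section{Growth of Sobolev norms}\label{S:7}

Assume that $m(0)-1\in H^{1/2}$, and fix $\om\in\Sigma$ with $d_\om\geq2$. We will show that $\eta_1(t)$ concentrates on intervals of length $|t|^{-\beta}$ for every $\beta<2$. Implicit constants may depend on the solution and on $\om$, but not on $t$. The first step is to show that
\[
\zeta(t):=\bigl(1-E_\om(t)\bigr)\xi_\om(t)
\]
does not concentrate.

\begin{lemma}\label{L:zeta}
For $0<\gamma<\frac12$,
\[
\sup_{t,a\in\R}\int_{|x-a|\le1}\frac{|\zeta(t,x)|^2}{|x-a|^{2\gamma}}\,dx<\infty.
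\]
\end{lemma}

\begin{proof}
In this proof, all objects are taken at time $t$. Let $w$ be as in Lemma~\ref{L:weights}. By that lemma and \eqref{Kker}, $wLw^{-1}$ is bounded and $K_w=wKw^{-1}$ is Hilbert--Schmidt, uniformly in $t$, $a$, and $\delta$. The norm $\|wp\|$ is also uniformly bounded, because $|p|\le1$ and $\|p\|$ is conserved. By \eqref{xphi}, the same is true of $\|wg\|$, where $g=(L-\om)\zeta$.

Let $z$ range over a small circle about $\om$, whose closed disk contains neither $\pm1$ nor any other point of the spectrum of $L$. This spectrum is symmetric, so \eqref{LK} gives
\[
w(L-z)^{-1}w^{-1}=(wLw^{-1}+z)(1-z^2-K_w^2)^{-1}.
\]
We use the following inequality, valid for trace-class $T$ with $1-T$ invertible \cite[Chapter V, Theorem 5.1]{GK}:
\[
\|(1-T)^{-1}\|\le\frac{\exp\|T\|_{\mathfrak S_1}}{|\det(1-T)|}.
\]
Take $T=(1-z^2)^{-1}K_w^2$. Since $w$ and $w^{-1}$ are bounded, the determinant equals $\det(1-(1-z^2)^{-1}K^2)$. This is independent of $t$ and $w$, and does not vanish on the circle. Thus $w(L-z)^{-1}w^{-1}$ is uniformly bounded there.

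As $E_\om g=0$, the function $(L-z)^{-1}g$ extends holomorphically to the disk, with value $\zeta$ at the center. The mean value property now bounds $\|w\zeta\|$ uniformly. Letting $\delta\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:growth}{\upshape(iii)}]
Write $v=v_\om$ and $\alpha=\langle\phi_\om,\xi_\om\rangle$. Expanding $E_\om(t)\xi_\om(t)$ by means of \eqref{eta} and Corollary~\ref{C:evol}, we may rewrite \eqref{xphi} as
\[
\Bigl(x-\alpha-vt-\sum_k\frac{|b_k|^2}{x-y_k}\Bigr)\phi_\om(t)=c_\om(t)q(t)+\zeta(t).
\]
Since $b_1\phi_\om(t)=(x-y_1)\eta_1(t)$, this says
\begin{equation}\label{key}
\bigl[G(x)-vt(x-y_1)\bigr]\eta_1(t)=b_1\bigl(c_\om(t)q(t)+\zeta(t)\bigr),
\end{equation}
where $G$ is a rational function, independent of $t$ and regular at $y_1$.

Let $I$ be a closed interval centered at $y_1$, of length at most one, containing no other $y_k$. For large $|t|$, the real part of the bracket in \eqref{key} has a zero $a(t)\in I$, and its derivative has modulus at least $v|t|/2$ on $I$. Therefore
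\[
|\eta_1(t,x)|\lesssim\frac{1+|\zeta(t,x)|}{|t|\,|x-a(t)|}\quad\text{for almost every }x\in I.
\]
Fix $0<\beta<2$, put $\delta=|t|^{-\beta}$, and choose $0<\gamma<\frac12$ with $\beta(1-\gamma)<1$. By Lemma~\ref{L:zeta},
\[
\int_{I\cap\{|x-a(t)|>\delta\}}|\eta_1(t)|^2\,dx\lesssim|t|^{-2}\delta^{-2(1-\gamma)}\longrightarrow0.
\]
We have already seen that $\eta_1(t)\to0$ in $L^2(\R\setminus I)$. Hence, by \eqref{rhosum}, for large $|t|$,
\begin{equation}\label{lower}
\int_{|x-a(t)|\le\delta}\rho(t,x)\,dx\geq\tfrac12(1-\om^2).
\end{equation}

Let $\frac12<s<1$. Splitting the integral that defines $\rho$ at $|x-y|=\ell$, we bound the left side of \eqref{lower} by a constant times
\[
\ell^{2s-1}\|m(t)\|_{\dot H^s}^2+\delta/\ell.
\]
Taking $\ell$ to be a large multiple of $\delta$ gives $\|m(t)\|_{\dot H^s}\gtrsim|t|^{\beta(s-1/2)}$. For $s\geq1$, the same bound follows by interpolating $\dot H^{3/4}$ between $\dot H^s$ and the conserved $\dot H^{1/2}$ norm. Since $\beta<2$ was arbitrary, this proves \eqref{growth}.

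Next, consider the degree. Suppose $f$ lies in the kernel of the Toeplitz operator with symbol $m$, that is, $f\in L^2_+$ and $mf\in L^2_-$. Then $h=\nu f$ satisfies $\nu S\bar\nu h=h$ and $\bar\nu S\nu h=-h$, so $Lh=0$. Likewise, multiplication by $\bar\nu$ maps the kernel of the adjoint Toeplitz operator into $\ker L$. Thus $\dim\ker L\geq|\deg m|$, and $|\deg m(0)|\geq2$ forces $d_0\geq2$.

Finally, take $\Phi(x)=x-1/x$ in \eqref{kinks}. Then
\[
m-1=\frac{-2ix}{(x-z_1)(x-z_2)},\qquad z_1=t-i+O(|t|^{-1}),\quad z_2=-1/z_1.
\]
The pole $z_1$ makes a bounded contribution to every $\dot H^s$ norm. At $z_2$, the residue and $|\Im z_2|$ both have size comparable to $t^{-2}$. Since $\|(x-z)^{-1}\|_{\dot H^s}$ is a constant multiple of $|\Im z|^{-s-1/2}$, the norm $\|m(t)\|_{\dot H^s}$ is comparable to $|t|^{2s-1}$ for large $|t|$. The exponent in \eqref{growth} therefore cannot be increased.
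\end{proof}

\end{document}
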